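# Multiple zero Lyapunov exponents are never $C^1$-robust

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold there is a $C^1$-dense set of diffeomorphisms for which *all* ergodic measures, except those on finitely many hyperbolic periodic orbits, have simple Lyapunov spectrum. In particular, no ergodic measure of such a map has two zero exponents. This gives a negative answer, in the $C^1$ topology, to a question of Bochi, Bonatti and Díaz. We also show that in dimension at least four the answer is positive in the $C^r$ topology for every $r>1$. The main tool is a form of convex integration whose exceptional set is small for all invariant measures at once.

## 1. Introduction

Let $M$ be a closed smooth manifold of dimension $d\ge2$. For an ergodic measure $\mu$ of a diffeomorphism, let $\lambda_1(\mu)\ge\dots\ge\lambda_d(\mu)$ be its Lyapunov exponents, and put
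$$\operatorname{gap}(\mu)=\min_{1\le i<d}\big(\lambda_i(\mu)-\lambda_{i+1}(\mu)\big).$$
The spectrum is *simple* if $\operatorname{gap}(\mu)>0$. The following question of Bochi, Bonatti and Díaz [BBD1] is Question 1 of Wang and Zhang [WZ].

> Is there a nonempty open set of diffeomorphisms, each of which has an ergodic measure with more than one zero Lyapunov exponent?

### Previous results

* One zero exponent can be $C^1$-robust. This was proved by Kleptsyn and Nalsky [KN], following [GIKN]. General criteria are given in [BBD2, BDK].
* There are $C^1$-open sets of *iterated function systems* having positive entropy ergodic measures whose fibre exponents all vanish [BBD1].
* For *$C^1$-generic* diffeomorphisms, a homoclinic class with saddles of indices $i$ and $i+k$, and no dominated splitting of intermediate index, carries an ergodic measure with $k$ zero exponents [WZ]. Díaz, Gelfert, Wang and Yang [DGWY] recently showed that, generically, every interior point of the periodic Lyapunov spectrum of a homoclinic class is the spectrum of an ergodic measure.
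* For *linear cocycles* over a shift, quasiconformal orbits can be robust in Hölder topologies [NRR]. Bochi [Bo] showed that for generic continuous cocycles over suitable zero-dimensional bases they are absent, apart from an obstruction in dimension two. That conclusion gives unbounded distortion along every orbit, with no exponential rate.
* Simple spectrum can be obtained by perturbation for bounded measurable cocycles over *one fixed measure* [AC], and on suitable horseshoes of a diffeomorphism [ACW].

To my knowledge, the question for diffeomorphisms has remained open.

### New results

**Theorem A.** *There is a dense set of $g\in\operatorname{Diff}^1(M)$ for which one can find*

* *a finite, possibly empty, union $F$ of hyperbolic periodic orbits,*
* *an open set $W\supset F$ such that $F$ is the maximal invariant subset of $\overline W$,*
* *a nondecreasing function $\Phi:[0,1]\to[0,\infty)$, positive on $(0,1]$,*

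*such that every ergodic measure $\mu$ of $g$ satisfies*
$$\operatorname{gap}(\mu)\ge\Phi\big(\mu(M\setminus W)\big).$$
*In particular, every ergodic measure not carried by $F$ has simple Lyapunov spectrum.*

**Corollary B.** *For a dense set of $g\in\operatorname{Diff}^1(M)$, every ergodic measure has at most one zero exponent. The question therefore has a negative answer in the $C^1$ topology, on every closed manifold.*

No domination or partial hyperbolicity is assumed. The set $F$ cannot be dispensed with, since non-real eigenvalues at a hyperbolic periodic orbit persist. By [KN], "at most one" cannot be improved. By [WZ], "dense" cannot be replaced by "residual". The regularity is also sharp.

**Theorem C.** *Let $d\ge3$ and $0<\alpha\le1$. There is a smooth diffeomorphism of $M$ with a $C^{1+\alpha}$-neighbourhood in which every map has an ergodic measure of positive entropy with exactly $d-2$ zero exponents.*

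So for $d\ge4$ the answer is positive in $C^r$ for every $r>1$. By Ruelle's inequality, $d-2$ is the largest number compatible with positive entropy. The case $r>1$, $d\le3$ of the question is not decided here. Theorem C adapts the covering arguments of [BBD1, FNR, NRR]. The main result is Theorem A.

### Method

There are two difficulties. First, a derivative cannot be prescribed freely, because a localized change of it has mean zero. We therefore use sawtooth perturbations, as in convex integration [Gr, MS], and create singular value gaps whichever slopes an orbit meets (§3).

Second, each perturbation changes the invariant measures. We arrange that the set where control is lost is small for *all* invariant measures of the perturbed map (§§2, 4). We then repair the map near this set, leaving a much smaller exceptional set (§5). The cost of one visit to the repaired region is known before the size of the exceptional set is chosen. This makes the losses summable (§6).

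## 2. Sets that are small for all invariant measures

Embed $M$ in a Euclidean space and put
$$d_0(f,g)=\sup|f-g|,\qquad d_1(f,g)=\sup\big(|f-g|+\|Df-Dg\|\big).$$
"Smooth" means $C^\infty$. An *orbit segment of length $n$* is a sequence $x,fx,\dots,f^{n-1}x$.

For a homeomorphism $f$ and a compact set $E$, the *orbit capacity* [SW] is
$$\operatorname{cap}_f(E)=\sup\{\mu(E):\mu\text{ an $f$-invariant probability}\}.$$
It is monotone, subadditive and $f$-invariant. If $\operatorname{cap}_f(E)<1/m$, then $E$ contains no point of period at most $m$.

**Lemma 2.1.** *If $\operatorname{cap}_f(E)<\delta$, there are a compact neighbourhood $E'$ of $E$ and an integer $q$ such that the following holds for every homeomorphism $g$ that is $C^0$-close to $f$. We have $\operatorname{cap}_g(E')<\delta$, and every $g$-orbit segment of length $n$ visits $E'$ at most $\delta n+q$ times.*

*Proof.* Let $\operatorname{cap}_f(E)<\delta'<\delta$. For some $q$, every $f$-orbit segment of length $q$ visits $E$ at most $\delta'q$ times. Otherwise a limit of empirical measures would give $E$ mass at least $\delta'$. By compactness, the same bound holds for a neighbourhood of $E$ and all nearby maps. Now cut orbits into pieces of length $q$. ∎

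Call a diffeomorphism *admissible* if it is smooth and has at most countably many periodic points. We use the following standard local form of the Kupka–Smale theorem.

**Lemma 2.2.** *Let $g$ be a smooth diffeomorphism and $V$ an open set. Suppose at most countably many periodic orbits avoid $V$. Then $g\circ\varphi$ is admissible for some smooth diffeomorphisms $\varphi$ arbitrarily close to the identity and equal to it off $V$.*

*Proof.* Such $\varphi$ form a Baire space in the $C^\infty$ topology. Fix $p\ge1$, $\rho>0$ and a compact $Q\subset V$. Require that $1$ is not an eigenvalue at any orbit of $g\varphi$ of period $p$ that meets $Q$ and whose points are at least $\rho$ apart. This condition is open, and it is dense by Sard's theorem. Intersect countably many such conditions. ∎

The next lemma is a smooth version of the small boundary property [Li].

**Lemma 2.3.** *Let $f$ be admissible, $Q$ compact, $\Omega\supset Q$ open and $\delta>0$. There is a compact $D\subset\Omega$ with $Q\subset\operatorname{int}D$ and $\operatorname{cap}_f(\partial D)<\delta$.*

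*Proof.* Take a smooth function $u$ that is negative on $Q$ and positive off $\Omega$. After adding a small constant, $\{u=0\}$ contains no periodic point. Fix $n$ with $d/(n+1)<\delta$. For some $\rho>0$ and all $x$ near $\{u=0\}$, the points $x,\dots,f^nx$ are $\rho$-separated.

Let $u_\omega=u+\sum\omega_i\chi_i$, where $(\chi_i)$ is a finite smooth partition of unity with supports of diameter less than $\rho$. For times $0=t_0<\dots<t_d\le n$, the map
$$(x,\omega)\mapsto\big(u_\omega(f^{t_j}x)\big)_j\in\mathbb R^{d+1}$$
is a submersion for such $x$. Its zero set has smaller dimension than the space of parameters $\omega$, so it projects to a null set of parameters. Thus, for almost every small $\omega$, no orbit segment of length $n+1$ meets $\{u_\omega=0\}$ more than $d$ times. Take $D=\{u_\omega\le0\}$. ∎

For the corners of a sawtooth perturbation we must move the map instead of the set.

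**Lemma 2.4.** *Let $h$ be a bi-Lipschitz homeomorphism of $M$. Let $S$ be a finite union of compact subsets of smooth hypersurfaces, let $V\supset S$ be open, and let $\delta>0$. There are smooth diffeomorphisms $\varphi$, supported in $V$ and arbitrarily $C^1$-close to the identity, with $\operatorname{cap}_{\varphi h}(S)<\delta$.*

*Proof.* Suppose no point of $S$ has period less than $n$. We claim that after an arbitrarily small perturbation of the stated kind:

1. no point of $S$ has period at most $n$;
2. no orbit segment of length $n+1$ meets $S$ more than $d$ times.

The lemma follows by applying this for $n=1,2,\dots$ until $d/(n+1)<\delta$.

Choose $\rho>0$ such that $hx,\dots,h^nx$ are $4\rho$-separated for all $x\in S$. Choose finitely many smooth vector fields $X_i$, with supports in $V$ of diameter less than $\rho$, that span the tangent space on a compact neighbourhood $S'$ of $S$. Put
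$$\varphi_\omega(y)=\exp_y\Big(\sum\omega_iX_i(y)\Big),\qquad h_\omega=\varphi_\omega h,$$
with $\omega$ uniformly distributed in a cube centred at $0$. If the cube is small enough, the following hold.

* The $\varphi_\omega$ are diffeomorphisms, the $h_\omega$ are uniformly Lipschitz, and no point of $S$ has $h_\omega$-period less than $n$.
* For $x\in S$ and $1\le j\le n$, the point $h(h_\omega^{j-1}x)$ is within $\rho$ of $h^jx$.
* $\mathbb P(\varphi_\omega(y)\in A)\le\text{const}\cdot\operatorname{vol}(A)$ for all $y\in M$ and all Borel sets $A$ in a fixed small neighbourhood of $S$. Indeed, only $y\in S'$ contribute, and for these some $d$ of the parameters give a change of variables with Jacobian bounded below.

For fixed $x\in S$, the $j$th step of the orbit involves only those $\omega_i$ for which $\operatorname{supp}X_i$ meets the ball $B(h^jx,\rho)$. These sets of indices are disjoint for different $j$. So the last estimate holds at each step, conditionally on the earlier steps.

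Take an $r$-net of $S$ with $O(r^{1-d})$ points. If (1) fails, some net point returns within $O(r)$ of itself at time $n$. If (2) fails, some net point enters the $O(r)$-neighbourhood of $S$, which has volume $O(r)$, at $d$ times in $[1,n]$. For a given net point, each event has probability $O(r^d)$. So failure has probability $O(r)$ for every small $r$, and hence probability zero. ∎

## 3. A game in linear algebra

Let $A$ be an isomorphism of $d$-dimensional Euclidean spaces, with singular values $\sigma_1\ge\dots\ge\sigma_d$. Put
$$\ell_i(A)=\log\|\wedge^iA\|,\qquad \ell(A)=\sum_{i=1}^{d-1}\ell_i(A),\qquad \gamma(A)=\min_{i<d}\log\frac{\sigma_i}{\sigma_{i+1}}\ge0.$$
The *defect* of a product is
$$\Delta(B,A)=\ell(B)+\ell(A)-\ell(BA).$$
It is a sum of nonnegative terms, one for each $i$. Since $\log(\sigma_i/\sigma_{i+1})=2\ell_i-\ell_{i-1}-\ell_{i+1}$, we have
$$\gamma(BA)\ge\gamma(B)+\gamma(A)-2\Delta(B,A).\tag{3.1}$$
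Given $C\ge1$, write $C_1=d^2\log(2C)$. We will often use this elementary fact:

> **(3.2)** Multiplication on either side by a map $R$ with $\|R^{\pm1}\|\le2C$ changes $\ell$ and $\gamma$ by at most $C_1$.

The first lemma is a form of the avalanche principle [GS].

**Lemma 3.1.** *For each $K>0$ there are $L=L(K)$ and $G=G(K)\ge2L+1$ with the following property. If $\gamma(H_j)\ge G$ and $\Delta(H_{j+1},H_j)\le K$ throughout a finite sequence, then*
$$\Delta(H_c\cdots H_b,\;H_{b-1}\cdots H_a)\le L\qquad(a<b\le c).$$

*Proof.* Put $\kappa=e^{-K}/2$ and $L=2d\log(32/\kappa)$. Take $G\ge2L+1$ with $e^{-G}\le\kappa^2/16$.

Fix $i$ and let $T_j=\wedge^iH_j/\|\wedge^iH_j\|$. Then $T_j$ is within $e^{-G}$ of a map $\langle s_j,\cdot\rangle u_j$, with $s_j,u_j$ unit vectors. Since $\|T_{j+1}T_j\|\ge2\kappa$, we get $|\langle s_{j+1},u_j\rangle|\ge\kappa$.

Let $\mathcal C_j(t)=\{z\ne0:|\langle s_j,z\rangle|\ge t|z|\}$. For $z\in\mathcal C_j(\kappa/4)$, the vector $y=T_jz$ is a nonzero multiple of $u_j+e$, where $|e|\le\kappa/4$. Hence
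$$0<|y|\le2|\langle u_j,y\rangle|,\qquad y\in\mathcal C_{j+1}(\kappa/2).$$

Let $T=T_c\cdots T_b$, and let $z\in\mathcal C_b(\kappa/2)$ be a unit vector. The ball of radius $\kappa/8$ about $z$ lies in $\mathcal C_b(\kappa/4)$. So the linear functional $\langle u_c,T\cdot\rangle$ has no zero on this ball, and its modulus there is at most twice its modulus at $z$. Thus $|Tz'|\le4|Tz|$ for all $z'$ in the ball. This gives $|Tz|\ge(\kappa/32)\|T\|$.

Apply this estimate to both factors, starting from the vector $s_a$, and sum the logarithms over $i$. ∎

### Strings and moves

A *string of length $N$* is a sequence of isomorphisms $A_k:T_{x_k}M\to T_{x_{k+1}}M$, $0\le k<N$, with arbitrary base points. Write $P_k=A_{k-1}\cdots A_0$ and $P_0=I$. Strings form a manifold, on which we use the coordinates $(x_k,P_k)_{k\le N}$.

A *rank-one interval* through a string is a family of strings with the same base points, of the form
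$$P_k+t\,v_k\otimes w,\qquad t\in[t_-,t_+],\quad t_-<0<t_+.$$
Here $w\ne0$ is a covector at $x_0$, $v_k\in T_{x_k}M$, and $v_0=0$.

In one *move*, we choose a rank-one interval through the current string, and an opponent replaces the string by one of its two ends. We can *force* a set of strings $\mathcal T$ *within* a set $\mathcal O$ if we can guarantee arrival in $\mathcal T$ after a bounded number of moves, using only intervals contained in $\mathcal O$.

An *$\eta$-modification* of $(A_k)$ is a string $(A_kR_k)$ with $\|R_k-I\|\le\eta$ for all $k$. We always take $0<\eta\le1/2$.

**Lemma 3.2 (removing a cancellation).** *There is $J=J(\eta,d)\ge0$ with the following property. Fix a string, an index $k$, an isomorphism $A$ onto $T_{x_k}M$, and an isomorphism $B$ defined on $T_{x_k}M$. In $d$ moves, through $\eta$-modifications that change only $A_k$, we can force $A_k$ to become $A_kR$ with*
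$$\ell(BRA)\ge\ell(B)+\ell(A)-J.$$

*Proof.* Fix an orthonormal basis of $T_{x_k}M$. The singular value decompositions give unit decomposable $i$-vectors $u_i,s_i$ such that, for all $R$,
$$\|\wedge^i(BRA)\|\ge\|\wedge^iB\|\,\|\wedge^iA\|\,|\langle s_i,(\wedge^iR)u_i\rangle|.$$
Consider the polynomial
$$p(S)=\prod_{i,D}\big\langle s_i,\wedge^i(I+SD)u_i\big\rangle,$$
where $D$ runs over the diagonal matrices with entries $\pm1$. No factor vanishes identically, since some linear map takes $u_i$ to $s_i$. By compactness of the set of possible $(u_i,s_i)$, the maximum of $|p|$ on $\{\|S\|\le\eta\}$ has a positive lower bound depending only on $\eta$ and $d$. Each factor has modulus at most $2^d$ there. So at a maximizing $S$, every factor is bounded away from zero.

Start from $D=0$ and let the opponent set its diagonal entries to $\pm1$, one at a time. Varying one entry over $[-1,1]$ in $A_k(I+SD)$ describes a rank-one interval of $\eta$-modifications. ∎

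**Lemma 3.3 (creating gaps).** *Given $C,\eta$ and $G>0$, there is $N$ with the following property. For every string of length $N$ with $\|A_k^{\pm1}\|\le C$, and every isomorphism $X$ defined on $T_{x_N}M$, we can force $\gamma(XP_N)>G$ within the set of $\eta$-modifications.*

*Proof.* For the current string write $Q=XP_N=Q_kP_k$. Put $J_1=J+4C_1$.

*Step 1: many times without cancellation.* As long as some index $k<N$ not yet used has $\Delta(Q_k,P_k)>J_1$, apply Lemma 3.2 at $k$, with $A=P_k$ and $B=Q_k$. This increases $\ell(Q)$ by more than $4C_1$. By (3.2), $|\ell(Q)-\ell(X)|\le NC_1$ at all times. So at most $N/2$ indices are used.

We end with a set $\mathcal I$ of at least $N/2$ unused indices such that $\Delta(Q_k,P_k)\le J_1$ for $k\in\mathcal I$. From now on $P_k,Q_k,Q$ refer to this string.

*Step 2: bounded projections.* Let $e_1,\dots,e_d$ be orthonormal right singular vectors of $Q$, in order of decreasing singular value. Let $\pi_j$ be the orthogonal projection onto $\mathbb Re_j$. We claim that
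$$\|P_k\pi_jP_k^{-1}\|\le2e^{J_1}\qquad(k\in\mathcal I).\tag{3.3}$$
Let $\xi=P_ke_1\wedge\dots\wedge P_ke_i$ and $\zeta=P_ke_{i+1}\wedge\dots\wedge P_ke_d$. Then $|\xi|\le e^{\ell_i(P_k)}$. Since $P_k=Q_k^{-1}Q$,
$$|\zeta|\le\|\wedge^{d-i}Q_k^{-1}\|\,|\det Q|\,e^{-\ell_i(Q)}=|\det P_k|\,e^{\ell_i(Q_k)-\ell_i(Q)}.$$
As $|\xi\wedge\zeta|=|\det P_k|$, we obtain $|\xi\wedge\zeta|/(|\xi||\zeta|)\ge e^{-J_1}$. This ratio is the product of the sines of the principal angles between the two subspaces. Hence the projection $P_k(\pi_1+\dots+\pi_i)P_k^{-1}$ has norm at most $e^{J_1}$. Taking differences gives (3.3).

*Step 3: separating the singular values.* For $0<b\le4dG$ put
$$\tau_k=\frac{|\mathcal I\cap[0,k)|}{|\mathcal I|},\qquad\theta=\frac1{1+e^b},\qquad s_k^-=\frac1{\theta e^{2b\tau_k}+1-\theta},\qquad s_k^+=e^{2b\tau_k}s_k^-.$$
Then $\theta s_k^++(1-\theta)s_k^-=1$, $s_0^\pm=1$ and $s_N^\pm=e^{\pm b}$. The family
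$$s_k(t)=1+t(s_k^+-s_k^-),\qquad t\in[-\theta,1-\theta],$$
joins $s^-$ to $s^+$. We have $s_{k+1}(t)=s_k(t)$ for $k\notin\mathcal I$, and in all cases
$$\big|\log\big(s_{k+1}(t)/s_k(t)\big)\big|\le16dG/N.$$
Indeed, this holds at both ends and passes to convex combinations.

We make $d$ moves. The $j$th move multiplies each $P_ke_j$ by $s_k(t)$, for a parameter $b=b_j$. This is a rank-one interval, with $w=\langle e_j,\cdot\rangle$.

All strings that occur have partial products $P_k\Lambda_k$, where $\Lambda_k=\sum_js_{j,k}\pi_j$. Their $k$th map is unchanged if $k\notin\mathcal I$. If $k\in\mathcal I$, it equals $A_kR_k$ with $R_k=P_k\Lambda_{k+1}\Lambda_k^{-1}P_k^{-1}$. By (3.3),
$$\|R_k-I\|\le2de^{J_1}\big(e^{16dG/N}-1\big),$$
which is at most $\eta$ for large $N$.

The final singular values are $\sigma_j(Q)e^{\pm b_j}$. Choose $b_j$ so that both numbers $\log\sigma_j(Q)\pm b_j$ are at distance more than $G$ from the logarithms of the $j-1$ values already fixed. This excludes a set of $b_j$ of length at most $4G(d-1)$, so it is possible. ∎

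## 4. Convex integration along a tower

Let $j_f(x)$ denote the string $(Df(f^kx))_{0\le k<N}$.

**Proposition 4.1.** *Let $f$ be admissible. Let $V$ be open with $V,fV,\dots,f^{N-1}V$ pairwise disjoint, and let $Y\subset V$ be compact. Let $\mathcal T\subset\mathcal O$ be open sets of strings with $j_f(V)\subset\mathcal O$. Suppose $\mathcal T$ can be forced within $\mathcal O$ from each string of $j_f(Y)$.*

*Then for every $\delta>0$ there are an admissible $g$ and a compact $B\subset Y$ such that:*

1. *$g=f$ outside a compact subset of $\bigcup_{k<N}f^kV$, and $g^kV=f^kV$ for $0\le k\le N$;*
2. *$j_g(V)\subset\mathcal O$ and $j_g(Y\setminus B)\subset\mathcal T$;*
3. *$d_0(f,g)<\delta$ and $\operatorname{cap}_g(B)<\delta$.*

*Proof.* Let $\mathcal T_r$ be the set of strings from which $r$ moves suffice. These sets are open, since a rank-one interval can be translated in charts. They increase with $r$, since the move with all $v_k=0$ is allowed. So $j_f(Y)\subset\mathcal T_r$ for some $r$.

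It suffices to treat $r=1$. Indeed, that case with target $\mathcal T_{r-1}$ gives $g_1$ and $B_1$, with $\delta/2$ in place of $\delta$. Take a compact neighbourhood $B_1'$ of $B_1$ with $\operatorname{cap}_{g_1}(B_1')<\delta/2$. Apply induction to $g_1$ and $Y\setminus\operatorname{int}B_1'$. If the new perturbation is small enough in $C^0$, the bound on $B_1'$ persists by Lemma 2.1. Add $Y\cap B_1'$ to the new exceptional set.

*Step 1: cells.* For $y\in Y$, choose a rank-one interval through $j_f(y)$ that lies in $\mathcal O$ and has both ends in $\mathcal T$. Fix charts at $y,\dots,f^Ny$. Choose $\rho>0$ so that, in these charts, the closed $2\rho$-neighbourhood of the interval lies in $\mathcal O$ and those of its ends lie in $\mathcal T$. Choose a neighbourhood of $y$, relatively compact in $V$, on which $j_f$ is within $\rho$ of $j_f(y)$.

Finitely many such neighbourhoods $\Omega_i$ cover $Y$. Denote their data by $\rho_i,w_i,v_{i,k},t_{i,\pm}$, and put $V'=\bigcup\Omega_i$.

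By Lemmas 2.3 and 2.1, there are compact sets $D_i\subset\Omega_i$ whose interiors cover $Y$, and an open set $E\supset\bigcup\partial D_i$ with $\operatorname{cap}_f(\overline E)<\delta/2$. The sets
$$Y_i=D_i\setminus\Big(E\cup\bigcup_{i'<i}D_{i'}\Big)$$
are compact and pairwise disjoint. Choose smooth functions $\chi_i:M\to[0,1]$ with disjoint supports, such that $\chi_i$ is supported in $\Omega_i$ and equals $1$ near $Y_i$.

*Step 2: sawteeth.* Let $s_i$ be a periodic piecewise linear function with slopes $t_{i,-}$ and $t_{i,+}$. For large $\lambda$ and $0\le k\le N$, define in the charts
$$\Psi_k(x)=f^k(x)+\lambda^{-1}\chi_i(x)\,s_i(\lambda w_i(x))\,v_{i,k}\qquad(x\in\operatorname{supp}\chi_i),$$
and put $\Psi_k=f^k$ elsewhere. Note that $\Psi_0=\mathrm{id}$. Off the corners,
$$D\Psi_k=Df^k+\chi_i\,s_i'(\lambda w_i)\,v_{i,k}\otimes w_i+O(\lambda^{-1}).$$
So on $\operatorname{supp}\chi_i$, the string $(\Psi_k(x),D\Psi_k(x))_k$ is within $2\rho_i$ of the chosen interval. On $Y_i$, it is within $2\rho_i$ of an end.

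Each $\Psi_k$ is a bi-Lipschitz homeomorphism. To see this, note that on coordinate balls of a radius independent of $\lambda$, its derivative lies in a compact convex set of invertible matrices. So it is bi-Lipschitz on these balls. Being uniformly close to $f^k$, it is globally injective, and it is onto by invariance of domain. It equals $f^k$ off $V'$, so it maps $V'$ onto $f^kV'$ and $V$ onto $f^kV$.

Put $h=\Psi_{k+1}\Psi_k^{-1}$ on $f^kV$ for $0\le k<N$, and $h=f$ elsewhere. This is a bi-Lipschitz homeomorphism with $h^k=\Psi_k$ on $V$. Fix $\lambda$ so large that $d_0(f,h)<\delta/2$ and $\operatorname{cap}_h(\overline E)<\delta/2$.

*Step 3: general position, then smoothing.* Let $S\subset V'$ be the set of points $x\in\operatorname{supp}\chi_i$, for some $i$, at which $\lambda w_i(x)$ is a corner of $s_i$. By Lemmas 2.4 and 2.1, there are a diffeomorphism $\varphi$ supported in $V'$, as $C^1$-close to the identity as we wish, and a compact neighbourhood $S'$ of $S$, such that
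$$\operatorname{cap}_{\varphi h}(S'\cup\overline E)<\delta.$$
Now round off the corners of each $s_i$, keeping its derivative in $[t_{i,-},t_{i,+}]$. Step 2 then produces a smooth diffeomorphism $\tilde h$. Round in such small intervals that the maps $\Psi_k$ change only inside $S'$, and that the last inequality holds for $\varphi\tilde h$. Put
$$g=\tilde h\varphi=\varphi^{-1}(\varphi\tilde h)\varphi,\qquad B=Y\cap\varphi^{-1}(S'\cup\overline E).$$
Then (1) and (3) hold if $\varphi$ and the rounding are small enough.

For $x\in V$ and $1\le k\le N$ we have $g^kx=\tilde h^k(\varphi x)$. The strings of $\tilde h$ over $\overline{V'}$ lie in a compact subset of $\mathcal O$. Those over $\bigcup Y_i\setminus S'$ lie in a compact subset of $\mathcal T$. Both compact sets are independent of $\varphi$ and of the rounding. For small $\varphi$ we also have $\varphi(Y)\subset\bigcup D_i$, and so $\varphi(Y\setminus B)\subset\bigcup Y_i\setminus S'$. Hence (2) holds if $\varphi$ was chosen close enough to the identity.

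Finally, a $g$-orbit that avoids $V'$ is an $f$-orbit. So Lemma 2.2, applied to $V'$, makes $g$ admissible by a perturbation small enough to preserve (1)–(3). ∎

## 5. The repair step

**Proposition 5.1.** *Given $C\ge1$ and $\varepsilon>0$, there are $m\in\mathbb N$ and $K>0$ with the following property.*

*Let $f$ be admissible, and suppose every $C^1$ map within $d_1$-distance $\varepsilon$ of $f$ is a diffeomorphism whose derivative and inverse derivative are bounded by $C$. Let $Z$ be a compact set with no point of period at most $m$. Let $O$ be a neighbourhood of $\bigcup_{j=0}^mf^jZ$, and let $\delta>0$.*

*Then there are an admissible $g$, an open $U\subset O$ and a compact $B$ such that:*

* **(a)** *$d_1(f,g)<\varepsilon$, $d_0(f,g)<\delta$ and $\operatorname{cap}_g(B)<\delta$.*
* **(b)** *$g=f$ outside a compact set $\Sigma\subset O$, and $Z\cup\Sigma\subset\bigcup_{|j|\le m}g^jU$.*
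* **(c)** *Every $x\in U\setminus B$ returns to $U$ in the past and in the future. If $a,b\ge1$ are the respective first return times, then $H^-=Dg^a(g^{-a}x)$ and $H^+=Dg^b(x)$ satisfy*
$$\gamma(H^\pm)\ge G(K),\qquad\Delta(H^+,H^-)\le K.$$

*Proof.* Put $\eta=\min\{1/2,\varepsilon/(4C)\}$, $K=J(\eta,d)+5C_1+1$ and $G=G(K)$. Let $m=N$ be given by Lemma 3.3 for the gap $G+2C_1$. Let $\mathcal O_f$ be the open set of strings satisfying
$$|x_{k+1}-f(x_k)|+\|A_k-Df(x_k)\|<\varepsilon/3\quad\text{for all }k.$$
It contains all $\eta$-modifications of the strings $j_f(x)$.

*Step 1: markers.* We use Krieger's construction [Kr]. Fix an integer $T>12/\delta$. Cover $Z$ by finitely many compact sets $D_1,\dots,D_p$. Choose them so that each is disjoint from its first $m$ iterates, and $f^jD_i\subset\operatorname{int}O$ for $0\le j\le m$. By Lemma 2.3, we can make their boundaries have arbitrarily small capacity without changing $p$. Define $U^0=\varnothing$ and
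$$U^i=U^{i-1}\cup\Big(D_i\setminus\bigcup_{|j|\le m}f^jU^{i-1}\Big).$$
Then $U_0:=U^p$ is disjoint from its first $m$ iterates, and $Z\subset\bigcup_{|j|\le m}f^jU_0$. Its boundary lies in the union of the sets $f^j\partial D_i$ with $|j|\le pm$. So we may assume there are open sets $E,E'$ with
$$\partial U_0\subset E\subset\overline E\subset E'\subset O,\qquad(2T+1)\operatorname{cap}_f(\overline{E'})<\delta/6.$$
Put $U=U_0\cup E$. This set is open, and $\overline U\setminus E'\subset\operatorname{int}U_0$.

Call a first return to $U$ *clean* if the intermediate iterates avoid $\overline U$. A clean return persists, with the same return time, under small changes of the point and $C^0$-small changes of the map.

Let $Y$ be the compact set of $x\in\overline U$ such that $f^jx\notin E'$ for $|j|\le T$, and $x$ returns to $\overline U$ within $T$ steps in both directions. For $x\in Y$, both first returns are clean and land in $\operatorname{int}U_0$. Their times $a(x),b(x)$ lie in $(m,T]$.

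The compact sets
$$L^\pm=\{x\in\overline U\setminus E':f^{\pm j}x\notin U\text{ for }1\le j\le T\}\subset U$$
have capacity at most $1/T$. Hence
$$U\setminus Y\subset B_0:=L^+\cup L^-\cup\bigcup_{|j|\le T}f^j\overline{E'},\qquad\operatorname{cap}_f(B_0)<\delta/3.$$

We now make two perturbations. Each is taken so small in $C^0$ that it preserves what has already been arranged: the capacity bounds, the clean returns on the compact sets in use, and the coverings of compact sets by iterates of $U$.

*Step 2: gaps.* The compact set $Y^*=Y\cup\{f^{-a(x)}x:x\in Y\}$ lies in $\operatorname{int}U_0$, and its points have clean forward returns. Choose an open set $V_1$ with $Y^*\subset V_1\subset\operatorname{int}U_0$, on whose closure forward returns are clean with times in $(m,T]$. Choose a compact neighbourhood $Y_1\subset V_1$ of $Y^*$.

Apply Proposition 4.1 to $V_1,Y_1,\mathcal O_f$, with target the strings in $\mathcal O_f$ such that
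$$x_0\in V_1,\qquad\gamma\big(Df^{\,b(x_0)-N}(x_N)\,P_N\big)>G+2C_1.$$
This target is open, and it can be forced by Lemma 3.3. We obtain $g_1$ and $B_1$. We arrange that $(T+1)\operatorname{cap}_{g_1}(B_1)<\delta/3$, and that $g_1^{-a(x)}x\in Y_1$ for all $x\in Y$.

At times $N,\dots,b(x)-1$, the $g_1$-orbit of a point $x\in Y_1$ is outside the tower over $V_1$, since otherwise it would have returned to $U$ earlier. Therefore
$$\gamma\big(Dg_1^{b(x)}(x)\big)>G+2C_1\qquad(x\in Y_1\setminus B_1).$$
Let $B_1'$ be a compact neighbourhood of $\bigcup_{j=0}^Tg_1^jB_1$ of capacity less than $\delta/3$. Put $Y_2=Y\setminus\operatorname{int}B_1'$. For $x\in Y_2$, both $Dg_1^{b(x)}(x)$ and
$$\hat H(x):=Dg_1^{a(x)}\big(g_1^{-a(x)}x\big)$$
have $\gamma>G+2C_1$.

*Step 3: defects.* Let $V_2\subset\operatorname{int}U_0$ be an open neighbourhood of $Y_2$ on which both returns are clean for $g_1$. Apply Proposition 4.1, with strings of length one, to $g_1,V_2,Y_2,\mathcal O_{g_1}$. The target consists of the strings in $\mathcal O_{g_1}$ such that
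$$x_0\in V_2,\qquad\Delta\big(Dg_1^{\,b(x_0)-1}(x_1)A_0,\ \hat H(x_0)\big)<J+C_1+1.$$
It can be forced by Lemma 3.2 and (3.2). We obtain $g$ and $B_2$ with $\operatorname{cap}_g(B_2)<\delta/3$. Put $B=B_0\cup B_1'\cup B_2$. Properties (a) and (b) hold by construction.

Let $x\in U\setminus B$, so that $x\in Y_2\setminus B_2$. Since $g=g_1$ outside a compact subset of $U$,
$$H^+=Dg_1^{b-1}(gx)\,Dg(x),$$
and $H^-$ differs from $\hat H(x)$ only in its rightmost factor. By (3.2),
$$\gamma(H^-)>G,\qquad\Delta(H^+,H^-)\le\Delta(H^+,\hat H(x))+4C_1<K.$$
Finally, $\gamma(Dg_1^{b-1}(g_1x))>G+C_1$ on the compact set $Y_2$. If $d_0(g,g_1)$ is small, this remains true with $gx$ in place of $g_1x$. So $\gamma(H^+)>G$. ∎

## 6. Proof of Theorem A

### 6.1 Estimates that survive a repair

Fix a compact set $Z_0$, to be specified in §6.2. For an orbit segment, write $n$ for its length, $\nu$ for its number of visits to $Z_0$, and $\gamma$ for the value of $\gamma$ on the derivative along it.

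Let $f$ be a diffeomorphism and $Z$ a compact set. Each of the following two conditions concerns all $f$-orbit segments that avoid $Z$.

* The pair $(f,Z)$ is *$\beta$-regular* if $\Delta(Df^{n-t}(f^tx),Df^t(x))\le\beta$ for $0\le t\le n$.
* For $0<c\le1$ and $\theta\ge0$, the pair satisfies $\mathsf G(c,\theta,\beta)$ if $\gamma\ge c(\nu-\theta n)-\beta$.

**Lemma 6.1.** *In Proposition 5.1, suppose $(f,Z)$ is $\beta$-regular. There is $\beta'\ge1$, depending only on $\beta,C,\varepsilon,d$, such that $(g,B)$ is $\beta'$-regular. Moreover, every $g$-orbit segment that avoids $B$ and visits $U$ exactly $r$ times satisfies*
$$\gamma\ge r-\beta'.\tag{6.1}$$
*If $(f,Z)$ also satisfies $\mathsf G(c,\theta,\beta)$, then every such segment satisfies*
$$\gamma\ge c(\nu-\theta n)-\beta'(r+1).\tag{6.2}$$

*Proof.* Call a $g$-orbit segment *plain* if none of its points, except possibly the first, lies in $U$. By (b), deleting at most $2m+1$ points from the ends of a plain segment leaves an $f$-orbit segment that avoids $Z$ and along which $Dg=Df$. Put $\beta^*=\beta+(2m+1)(3C_1+1)$. By (3.2), every way of cutting a plain segment in two has defect at most $\beta^*$. Under $\mathsf G(c,\theta,\beta)$, a plain segment also satisfies
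$$\gamma\ge c(\nu-\theta n)-\beta^*.\tag{6.3}$$
This settles the case $r=0$.

Now take a segment that avoids $B$ and visits $U$ at times $t_1<\dots<t_r$, where $r\ge1$. By (c), there are a preceding visit $t_0<0$ and a following visit $t_{r+1}\ge n$. The derivatives along the blocks $[t_j,t_{j+1})$, $0\le j\le r$, satisfy the hypotheses of Lemma 3.1. All these blocks are plain.

Write $\ell[s,t]$ and $\gamma[s,t]$ for the values on the derivative from time $s$ to time $t$. For a finite set of times $s_0<\dots<s_q$, define its *excess* as
$$\sum_{j=1}^q\ell[s_{j-1},s_j]-\ell[s_0,s_q].$$
Adjoining a time, inside or outside the range, increases the excess by a defect. In particular, the excess is monotone under inclusion.

Take any three times in $[0,n]$. The endpoints of blocks containing them form a set of at most six times. By Lemma 3.1, this set has excess at most $4L$, where $L=L(K)$. Adjoining each of the three given times cuts a plain segment, so it adds at most $\beta^*$. By monotonicity, every defect within $[0,n]$ is at most
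$$\beta^{**}=4L+3\beta^*.$$

By (3.1) and $G(K)\ge2L+1$, we have $\gamma[t_1,t_r]\ge r-1$. Attaching the two end pieces gives $\gamma[0,n]\ge r-1-4\beta^{**}$.

Alternatively, cut at $t_1,\dots,t_r$ into $r+1$ plain segments. Then (3.1) and (6.3) give
$$\gamma[0,n]\ge c(\nu-\theta n)-(r+1)(\beta^*+2\beta^{**}).$$
Take $\beta'=\beta^*+4\beta^{**}+1$. ∎

### 6.2 The initial map

Let $f\in\operatorname{Diff}^1(M)$. Take any small $\varepsilon>0$, and $C\ge1$, such that every $C^1$ map within $3\varepsilon$ of $f$ is a diffeomorphism whose derivative and inverse derivative are bounded by $C$. Put $\varepsilon_0=\varepsilon$. Let $m_0$ be the integer of Proposition 5.1 for $(C,\varepsilon_0)$.

By the Kupka–Smale theorem and a local $C^1$ perturbation, there is a smooth $f_0$ with $d_1(f,f_0)<\varepsilon$ and the following properties. The set $F$ of its points of period at most $m_0$ consists of finitely many hyperbolic orbits. Near $F$, the map $f_0$ is linear in suitable charts, and the return matrices are diagonalizable over $\mathbb C$.

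Choose a small open neighbourhood $W$ of $F$ such that $F$ is the maximal invariant subset of $\overline W$. By Lemma 2.2, applied to $M\setminus\overline W$, we may assume that $f_0$ is admissible. Put $Z_0=M\setminus W$.

An orbit segment in $W$ follows one orbit of $F$. Up to factors that are bounded together with their inverses, its derivative is a power of the return matrix. So its value of $\ell$ is $n$ times a constant depending on that orbit, plus $O(1)$. Hence $(f_0,Z_0)$ is $\beta_0$-regular for some $\beta_0$.

Choose a compact neighbourhood $O_0$ of $\bigcup_{j=0}^{m_0}f_0^jZ_0$ that is disjoint from $F$. By hyperbolicity, there are an open set $W'$ with $F\subset W'\subset W\setminus O_0$, and a number $\varepsilon'\in(0,\varepsilon)$, such that:

> **(6.4)** If a diffeomorphism equals $f_0$ on $F$ and is $\varepsilon'$-$C^1$-close to $f_0$ on $W'$, then its only full orbits in $W'$ are those of $F$.

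By compactness, there is a closed $d_0$-ball $\mathcal N_0$ about $f_0$ such that, for every homeomorphism in $\mathcal N_0$, each full orbit in $\overline W$ lies in $W'$.

Fix numbers $\varepsilon_k>0$, $k\ge1$, with sum less than $\varepsilon'$. Let $m_k$ be the integer of Proposition 5.1 for $(C,\varepsilon_k)$.

### 6.3 The induction

Step $k\ge0$ applies Proposition 5.1 to $(f_k,Z_k,O_k)$ with size $\varepsilon_k$. We call the resulting map $f_{k+1}$ and its exceptional set $Z_{k+1}$. For $k\ge1$ we maintain the following statement, with constants $1\ge c_1\ge c_2\ge\dots>0$.

> $(\mathrm H_k)$ The pair $(f_k,Z_k)$ is $\beta_k$-regular and satisfies $\mathsf G(c_j,\,2^{1-j}-2^{1-k},\,\beta_k)$ for $1\le j\le k$. The constants $c_k$ and $\beta_k$ do not depend on the value of $\delta$ used in step $k-1$.

Let $\beta_k'$ be the constant of Lemma 6.1 for $(\beta_k,C,\varepsilon_k)$.

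*Step $0$ gives $(\mathrm H_1)$.* Property (b) gives $\nu\le(2m_0+1)r+2m_0$. So (6.1) yields $(\mathrm H_1)$ with $c_1=1/(2m_0+1)$ and $\beta_1=\beta_0'+1$.

*The choice of $\delta$ in step $k-1$.* Since $c_k$ and $\beta_k$ are known in advance, we first choose an integer $n_k$ and a number $\delta_k>0$ such that
$$n_k>\max\{n_{k-1},k\beta_k\},\qquad n_k\delta_k\le2^{-k},\qquad\beta_k'\delta_k\le2^{-k}c_k,\qquad\delta_k<1/m_0.\tag{6.5}$$
Here $n_0=0$. We then perform step $k-1$ with $\delta$ so small that
$$\operatorname{cap}_{f_k}(Z_k)<\frac{\delta_k}{m_k+1}$$
and $f_k$ lies in the interior of each previously chosen ball $\mathcal N_j$, $j<k$. In particular, $Z_k$ has no point of period at most $m_k$, as step $k$ requires.

Lemma 2.1 now gives a compact neighbourhood $O_k$ of $\bigcup_{j=0}^{m_k}f_k^jZ_k$, an integer $q_k$, and a closed $d_0$-ball $\mathcal N_k$ about $f_k$. For every homeomorphism in $\mathcal N_k$, the set $O_k$ has capacity less than $\delta_k$, and orbit segments visit it at most $\delta_kn+q_k$ times.

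Inductively, $f_k=f_0$ on $F$. Since $\delta_k<1/m_0$, the set $O_k$ misses $F$. So step $k$ does not change the map near $F$.

*Step $k$ gives $(\mathrm H_{k+1})$.* Whatever $\delta$ is used in step $k$, we have $U\subset O_k$. As $f_{k+1}\in\mathcal N_k$, it follows that $r\le\delta_kn+q_k$. For $j\le k$, (6.2) and (6.5) give
$$\gamma\ge c_j\big(\nu-(2^{1-j}-2^{-k})n\big)-\beta_k'(q_k+1).$$
Next, take (6.2) for $j=k$, where $\theta=0$, and add $\beta_k'$ times (6.1). The terms in $r$ cancel, leaving
$$\gamma\ge\frac{c_k}{1+\beta_k'}\,\nu-\beta_k'.$$
Thus $(\mathrm H_{k+1})$ holds with $c_{k+1}=c_k/(1+\beta_k')$ and $\beta_{k+1}=\beta_k'(q_k+1)$.

### 6.4 The limit

The maps $f_k$ converge in $C^1$ to a diffeomorphism $g$ with $d_1(f,g)<3\varepsilon$. It belongs to every $\mathcal N_k$. It agrees with $f_0$ to first order on $F$, and it is $\varepsilon'$-close to $f_0$ on $W'$. So the orbits of $F$ are hyperbolic for $g$. By (6.4) and the choice of $\mathcal N_0$, they form the maximal invariant subset of $\overline W$.

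Let $\mu$ be any ergodic measure of $g$. Then $\mu(O_i)<\delta_i$ for all $i\ge1$. Let $X_k$ be the set of points whose $g$-orbit segment of length $n_k$ meets $\bigcup_{i\ge k}O_i$. By (6.5),
$$\mu(X_k)\le n_k\sum_{i\ge k}\delta_i\le2^{1-k}.$$
By the Borel–Cantelli lemma, almost every $x$ lies outside $X_k$ for all large $k$.

Outside $\bigcup_{i\ge k}O_i$ we have $g=f_k$ and $Dg=Df_k$. So for $x\notin X_k$, the segment of length $n_k$ starting at $x$ is an $f_k$-orbit segment that avoids $Z_k$. For $j\le k$, statement $(\mathrm H_k)$ gives
$$\frac1{n_k}\gamma\big(Dg^{n_k}(x)\big)\ge c_j\Big(\frac1{n_k}\sum_{t<n_k}\mathbf 1_{Z_0}(g^tx)-2^{1-j}\Big)-\frac1k.$$
Let $k\to\infty$. The theorems of Oseledets and Birkhoff yield
$$\operatorname{gap}(\mu)\ge c_j\big(\mu(Z_0)-2^{1-j}\big)\qquad\text{for every }j.$$
Take $\Phi(t)=\sup_jc_j\max\{0,t-2^{1-j}\}$.

If $\mu(Z_0)=0$, then almost every orbit stays in $W$, so $\mu$ is carried by $F$. This proves Theorem A.

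A measure on $F$ has no zero exponent, and a measure with simple spectrum has at most one. This proves Corollary B. ∎

## 7. Proof of Theorem C

Put $k=d-2$, and use coordinates $(x,y,z)\in\mathbb R\times\mathbb R^k\times\mathbb R$.

**Frames.** Let $\mathcal F$ be the manifold of triples consisting of a line $E_1$, a hyperplane $E_2\supset E_1$, and a basis of $E_2/E_1$. The group $GL(d,\mathbb R)$ acts smoothly on $\mathcal F$. Let $\zeta_*$ consist of the $z$-axis, the hyperplane $\{x=0\}$, and the standard basis of the $y$-space. Near $\zeta_*$ we use the coordinates
$$(a,b,c,Q)\longmapsto\begin{pmatrix}1&a&c\\0&I&b\\0&0&1\end{pmatrix}\operatorname{diag}(1,Q,1)\,\zeta_*,$$
with the maximum of the four operator norms. In these coordinates, $\operatorname{diag}(\lambda,L,\lambda^{-1})$ acts linearly:
$$(a,b,c,Q)\mapsto(\lambda aL^{-1},\ \lambda Lb,\ \lambda^2c,\ LQ).\tag{7.1}$$
Let $\mathcal K$ be the closed ball of radius $1/4$ about $\zeta_*=(0,0,0,I)$.

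**The map.** Put $\eta=1/100$. Choose a finite $\eta$-dense family $(y_j,Q_j)$ in $\{|y|\le1/4\}\times\{\|Q-I\|\le1/4\}$. List each pair twice, once with label $0$ and once with label $1$. Choose distinct numbers $t_j\in(-1/2,1/2)$.

Take $0<\lambda\le\eta$ so small that $(2\lambda)^\alpha\le1/4$ and the intervals $I_j=[t_j-2\lambda,t_j+2\lambda]$ are disjoint. On $R_j=\{|x|\le2,\ |y|\le1,\ z\in I_j\}$ define
$$f(x,y,z)=\big(\lambda x+t_j,\ Q_j^{-1}(y-y_j),\ (z-t_j)/\lambda\big).$$
These are orientation-preserving affine maps of disjoint convex bodies, with disjoint images. By the disc theorem, they extend to a compactly supported smooth diffeomorphism of $\mathbb R^d$. We place it in a chart of $M$. On each $R_j$, the action (7.1) of $Df$ has norm at most $2$.

**An invariant family of curves.** A *framed curve* consists of:

* a graph $\Gamma(z)=(x(z),y(z),z)$ over $[-1,1]$, where $|x|\le1$, $|y|\le1/4$, and $x,y$ are $\eta$-Lipschitz;
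* a map $\zeta:[-1,1]\to\mathcal K$ with $\alpha$-Hölder constant at most $\eta$.

Write $\hat g(p,\zeta)=(g(p),Dg(p)\zeta)$.

*Claim.* Let $g$ be $C^{1+\alpha}$-close to $f$. For every framed curve and either label, there is an index $j$ with that label such that the $\hat g$-image of the part over $I_j$ contains a framed curve.

Choose $j$ with $(y_j,Q_j)$ within $\eta$ of $(y(0),Q(0))$. It is then within $2\eta$ of $(y(z),Q(z))$ for every $z$. Denote image coordinates by primes. Under $\hat f$, the image of the part over $I_j$ satisfies
$$|x'|\le\tfrac12+\lambda,\qquad|y'|\le3\eta,\qquad\|\zeta'-\zeta_*\|\le3\eta.$$
So the required pointwise bounds hold for all $g$ that are $C^1$-close to $f$.

For such $g$, the new coordinate $z'$ increases with slope at least $1/(2\lambda)$, and its range contains $[-1,1]$. The coordinates $x',y'$ are $3\eta$-Lipschitz in $z$, hence $\eta$-Lipschitz in $z'$.

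As a function of $z$, the frame $\zeta'=Dg(\Gamma(z))\zeta(z)$ has Hölder constant at most
$$3\eta+\text{const}\cdot[Dg]_{\alpha,R_j}.$$
Since $Df$ is constant on $R_j$, this is at most $4\eta$ when $g$ is $C^{1+\alpha}$-close to $f$. As a function of $z'$, the Hölder constant is then at most $4\eta(2\lambda)^\alpha\le\eta$. This proves the claim.

**The measure.** Let $\Lambda$ be the compact set of pairs $(p,\zeta)$ whose forward $\hat g$-orbit stays in $(\bigcup R_j)\times\mathcal K$. By the claim and a nested intersection, the sequence of labels defines a factor map from $\Lambda$ onto the one-sided full shift on two symbols.

Lift the $(\frac12,\frac12)$ Bernoulli measure to an ergodic $\hat g$-invariant measure on $\Lambda$, and let $\mu$ be its projection to $M$. Then $\mu$ is ergodic. The labels depend only on $p$, so $h_\mu(g)\ge\log2$.

Over $\Lambda$, the derivative preserves the flag $E_1\subset E_2$. It expands $E_1$ uniformly and contracts $\mathbb R^d/E_2$ uniformly. On $E_2/E_1$ it carries the given basis to the given basis, and these bases stay in the compact set $\mathcal K$. So all $k$ exponents of this quotient vanish.

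The spectrum of a block triangular cocycle is the union of the spectra of its diagonal blocks. Hence $\mu$ has exactly $d-2$ zero exponents. ∎

## References

[AC] L. Arnold, N. D. Cong, *Linear cocycles with simple Lyapunov spectrum are dense in $L^\infty$*, Ergodic Theory Dynam. Systems 19 (1999).

[ACW] A. Avila, S. Crovisier, A. Wilkinson, *$C^1$ density of stable ergodicity*, arXiv:1709.04983.

[Bo] J. Bochi, *Removing quasiconformal orbits*, arXiv:2507.13519.

[BBD1] J. Bochi, C. Bonatti, L. J. Díaz, *Robust vanishing of all Lyapunov exponents for iterated function systems*, Math. Z. 276 (2014), 469–503.

[BBD2] J. Bochi, C. Bonatti, L. J. Díaz, *Robust criterion for the existence of nonhyperbolic ergodic measures*, arXiv:1502.06535.

[BDK] C. Bonatti, L. J. Díaz, D. Kwietniak, *Robust existence of nonhyperbolic ergodic measures with positive entropy and full support*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021), 1643–1672.

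[DGWY] L. J. Díaz, K. Gelfert, X. Wang, J. Yang, *Lyapunov spectrum of homoclinic classes*, arXiv:2604.25063.

[FNR] A. Fakhari, M. Nassiri, H. Rajabzadeh, *Stable local dynamics: expansion, quasi-conformality and ergodicity*, preprint.

[GIKN] A. Gorodetski, Yu. Ilyashenko, V. Kleptsyn, M. Nalsky, *Nonremovability of zero Lyapunov exponents*, Funct. Anal. Appl. 39 (2005), 21–30.

[Gr] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).

[KN] V. Kleptsyn, M. Nalsky, *Stability of the existence of nonhyperbolic measures for $C^1$ diffeomorphisms*, Funct. Anal. Appl. 41 (2007), 271–283.

[Kr] W. Krieger, *On the subsystems of topological Markov chains*, Ergodic Theory Dynam. Systems 2 (1982).

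[Li] E. Lindenstrauss, *Lowering topological entropy*, J. Anal. Math. 67 (1995).

[MS] S. Müller, V. Šverák, *Convex integration for Lipschitz mappings and counterexamples to regularity*, Ann. of Math. 157 (2003).

[NRR] M. Nassiri, H. Rajabzadeh, Z. Reshadat, *Cocycles with quasi-conformality I: stability and abundance*, preprint; see also the account in [Bo].

[SW] M. Shub, B. Weiss, *Can one always lower topological entropy?*, Ergodic Theory Dynam. Systems 11 (1991).

[WZ] X. Wang, J. Zhang, *Ergodic measures with multi-zero Lyapunov exponents inside homoclinic classes*, arXiv:1604.03342.
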